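\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}

\begin{document}

\title[Local Fatou theorems in arbitrary rank]{Local Fatou theorems of Calder\'on and Carleson on symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which forms of the local Fatou theorem hold at the Furstenberg boundary of a Riemannian symmetric space of noncompact type. Calder\'on's theorem, which assumes a two-sided bound, holds for harmonic functions in every rank. Carleson's theorem, which assumes a one-sided bound, fails for harmonic functions on every space of rank at least two. For strongly harmonic functions it holds, with restricted limits. For these functions it is enough to have a lower bound on a tube of logarithmic width around one regular geodesic ray, or a two-sided bound on any tube whose width tends to infinity. Examples show that both widths are of the right order.
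\end{abstract}
\maketitle

\section{Introduction}
In this article, a symmetric space is a Riemannian symmetric space $X=G/K$ of noncompact type. A function on $X$ is called \emph{harmonic} if the Laplace--Beltrami operator annihilates it. It is called \emph{strongly harmonic} if it is annihilated by every $G$-invariant differential operator which annihilates the constants. The two notions agree in rank one, and for bounded functions in any rank.

The classical theorem of Fatou gives boundary values to a harmonic function which is bounded everywhere. Its local form asks for a bound only in the regions along which the limit is taken.

\begin{theorem}[\cite{Cal,Car}]\label{euclid}
Let $u$ be a real harmonic function on $\R^{l+1}_+$ and let $E\subset\R^l$. If every point of $E$ is the vertex of a truncated cone on which $u$ is bounded below, then $u$ has a finite nontangential limit at almost every point of $E$.
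\end{theorem}

With a two-sided bound this is due to Privalov for $l=1$ and to Calder\'on \cite{Cal} in general. Calder\'on also treated separately harmonic functions on products of half spaces. The one-sided statement is Carleson's \cite{Car}. On a symmetric space, cones are replaced by the admissible domains of Kor\'anyi \cite{Ko}, and in 1976 Kor\'anyi and Putz obtained the following.

\begin{theorem}[\cite{KP}]\label{rankone}
Let $u$ be harmonic on a symmetric space of rank one. If $u$ is bounded on a truncated admissible domain at each point of a subset $E$ of the boundary, then $u$ has an admissible limit at almost every point of $E$.
\end{theorem}

Kor\'anyi and Taylor \cite{KT} strengthened this by comparing admissible limits with fine limits, and products of rank one spaces were studied in \cite{KP2}. The later extensions concern negatively curved and Gromov hyperbolic manifolds (see \cite{Mo,Pe}), and therefore exclude flats. In higher rank the convergence of Poisson integrals is well understood \cite{HK,Ko,KW,St,Sj}. To our knowledge, however, the question whether Theorems \ref{euclid} and \ref{rankone} extend to general symmetric spaces has remained open, already for $SL(3,\R)/SO(3)$.

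Here we answer this question for the Furstenberg boundary. The terminology is explained in Definition \ref{regions}. Theorem \ref{rankone} turns out to hold in every rank (Theorem \ref{calderon}). Carleson's theorem is false for harmonic functions on every space of rank at least two, even if we ask for limits along a single regular direction (Theorem \ref{sharp}). It is true for strongly harmonic functions, with restricted limits (Corollary \ref{carleson}).

The last statement follows from our main result, Theorem \ref{main}, which needs a bound only on a thin part of the admissible domain. Consider a tube around a regular geodesic ray whose width inside the flat is $w(t)$ at time $t$. A two-sided bound on such tubes gives convergence almost everywhere as soon as $w(t)\to\infty$. A one-sided bound does so when $w(t)$ is a large multiple of $\log t$. Bounded width is insufficient on every space of higher rank. For one-sided bounds, a small multiple of $\log t$ is insufficient already on the bidisc.

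Theorem \ref{calderon} is proved by adapting Calder\'on's barrier argument. For one-sided bounds we use martingales and conditioning on the exit point, as in \cite{BD,KT,Mo}. That method depends on the conditioned Brownian motion passing near each point of the geodesic ray with probability bounded below, which is false in higher rank. We replace Brownian motion by a random walk whose law is changed at every step so as to push it back to the ray. A strongly harmonic function remains a martingale under this steering. For slowly widening tubes we use instead a conservation law, of the kind underlying the theory of boundary values of eigenfunctions (see \cite{BS}). We combine it with the technique of dilating the function and identifying its normal limits by their boundary data, used by Ramey and Ullrich \cite{RU} on half spaces and by Ray and Sarkar \cite{RS} on harmonic $NA$ groups.

The letters $c$, $C$ stand for positive constants which may vary from line to line. Section 2 fixes the notation and lists the known results that we need. Section 3 contains the conservation law and the construction of the steered walk. The theorems and the counterexamples are stated and proved in Section 4.

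\section{Preliminaries on symmetric spaces}
We refer to \cite{He} for the structure theory used below. Let $G$ be a connected semisimple Lie group with finite centre and no compact factors, and $K$ a maximal compact subgroup. Let $\fa$ be a Cartan subspace, of dimension $r=\operatorname{rank}X$, and let $A=\exp\fa$. We fix an open Weyl chamber $\fa^+$. We write $W$ for the Weyl group, $\rho$ for half the sum of the positive roots with multiplicities, and $H_\rho\in\fa^+$ for the vector dual to $\rho$. We put
\[
\fn=\bigoplus_{\alpha>0}\fg_{-\alpha},\qquad N=\exp\fn,\qquad m^Y=e^Yme^{-Y}\quad(m\in N,\ Y\in\fa).
\]
Thus $m\mapsto m^Y$ is a contraction when $Y\in\fa^+$. Its Jacobian is $e^{-2\rho(Y)}$. The Haar measure of $E\subset N$ is denoted by $|E|$.

The group $S=NA$, with Lie algebra $\fs$, acts simply transitively on $X$. We identify $X$ with $S$, and the base point $o$ with the identity. The distance $d$ and the volume are then left invariant. The ball of centre $x$ and radius $R$ is $B(x,R)$. For $x=ne^Y$ we set $Y(x)=Y$, so that
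\[
Y(xs)=Y(x)+Y(s),\qquad |Y(x)-Y(y)|\le d(x,y).
\]

The Furstenberg boundary is $G/MAN^+$, where $M$ is the centralizer of $A$ in $K$ and $N^+$ is opposite to $N$. We identify $N$ with its open orbit in the boundary, which has full measure. The action of $S$ on this orbit is $(ne^Y)\cdot m=nm^Y$. The $K$-invariant probability measure $\nu$ has a positive continuous density on $N$. The Poisson integral of $f\in L^\infty(N)$ is
\[
Pf(x)=\int_Nf(x\cdot m)\,d\nu(m)=\int_NP(x,n)f(n)\,dn .
\]
The functions $Pf$ and $P(\cdot,n)>0$ are strongly harmonic. If $h=P(\cdot,o)$, then
\begin{equation}\label{kernel}
P(ne^Zx,n)=e^{2\rho(Z)}h(x),\qquad n\in N,\ Z\in\fa .
\end{equation}
For a Borel set $E\subset N$ we write $\omega_E=P(\mathbf 1_{N\setminus E})$.

For $\lambda\in\fa^*$ let $e_\lambda(x)=e^{(\lambda-\rho)(Y(x))}$. By a theorem of Harish-Chandra, every $G$-invariant differential operator $D$ satisfies $De_\lambda=c_D(\lambda)e_\lambda$, and $D\mapsto c_D$ is an isomorphism onto the algebra of $W$-invariant polynomials. In particular, $e_\lambda$ is strongly harmonic when $\lambda\in W\rho$.

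A continuous function $u$ is strongly harmonic if and only if $\int_Ku(xky)\,dk=u(x)$ for all $x\in S$ and $y\in X$. By a \emph{step} we mean a $K$-invariant, compactly supported, absolutely continuous probability measure $\kappa$ on $X$. Its \emph{drift} and its averaging operator are
\[
b(\kappa)=\int Y(s)\,d\kappa(s),\qquad \mathcal M_\kappa u(x)=\int u(xs)\,d\kappa(s).
\]
Hence a strongly harmonic $u$ satisfies $\mathcal M_\kappa u=u$ for \emph{every} step $\kappa$.

If $u$ is harmonic and $D$ is a left invariant differential operator on $S$, interior estimates and Harnack's inequality give
\begin{equation}\label{interior}
|Du(x)|\le C_D\sup_{B(x,1)}|u|,\qquad\text{and}\qquad |Du(x)|\le C_D\,u(x)\ \text{ if $u>0$ on $B(x,1)$.}
\end{equation}
We shall also use the following known results.

\begin{lemma}\label{known}
\begin{enumerate}
\item[i)] \textup{(\cite{Fu})} A bounded function on $X$ which is harmonic, or is fixed by $\mathcal M_\kappa$ for some step $\kappa$, equals $Pf$ for some $f\in L^\infty(N)$.
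\item[ii)] \textup{(\cite{KW,Sj})} Let $f\in L^\infty(N)$. For almost every $n\in N$, we have $Pf(ne^Yx)\to f(n)$ as $\min_{\alpha>0}\alpha(Y)\to\infty$, locally uniformly in $x\in X$.
\item[iii)] \textup{(\cite{AJ})} The Green function $\mathcal G(o,x)$ of $X$ tends to zero as $x\to\infty$. For $H\in\fa^+$ and $t\geq1$,
\[
\mathcal G(o,e^{tH})\le C_H\,t^{-(r-1)/2}e^{-2t\rho(H)}.
\]
\end{enumerate}
\end{lemma}

Fix a basis $\{V_i\}$ of $\fn$ with $V_i\in\fg_{-\alpha_i}$. Given $H\in\fa^+$, we set
\[
a_i=\alpha_i(H),\qquad \Big\|\exp\sum x_iV_i\Big\|=\max_i|x_i|^{1/a_i},\qquad O_c=\{m\in N:\|m\|<c\}.
\]
Then $\|m^{tH}\|=e^{-t}\|m\|$. These dilations make $N$ a homogeneous group, so Lebesgue's differentiation theorem holds for the sets $nO_c$ as $c\to0$ (see \cite{FS}).

We can now describe the approach regions.

\begin{definition}\label{regions}
For $n\in N$, $\Sigma\subset\fa$ and a nonempty open set $U\subset N$, let
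\[
\Gamma(n,\Sigma,U)=\{ne^Yv: Y\in\Sigma,\ v\in U\}.
\]
\begin{enumerate}
\item[i)] If $\Sigma=\{Y:\alpha(Y)>T\text{ for all }\alpha>0\}$ for some $T$, this set is a (truncated) \emph{admissible domain} at $n$.
\item[ii)] Let $\Theta\subset\fa^+$ be compact and convex. A \emph{$\Theta$-path} is a map $\gamma:[0,\infty)\to\fa$ with $\gamma(t')-\gamma(t)\in(t'-t)\Theta$ for $t'>t$. The basic example is a ray $\gamma(t)=tH$ with $H\in\fa^+$.
\item[iii)] If $\Sigma=\bigcup_{t\ge T}\{Y:|Y-\gamma(t)|\le w(t)\}$ for some $T\geq 1$, then $\Gamma(n,\Sigma,U)$ is a \emph{tube of width $w$ around $\gamma$} at $n$.
\item[iv)] A function $u$ has the \emph{admissible limit} $L\in\mathbb C$ at $n$ if $u(ne^Yx)\to L$ as $\min_{\alpha>0}\alpha(Y)\to\infty$, locally uniformly in $x\in X$.
\item[v)] It has the \emph{restricted limit} $L\in\mathbb C$ \emph{along $\gamma$} at $n$ if $u(ne^{\gamma(t)}x)\to L$ as $t\to\infty$, locally uniformly in $x\in X$.
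\end{enumerate}
\end{definition}

\begin{remark}\label{closed}
In our hypotheses $U$ may be arbitrarily small, and $U$, $T$ and the bound may depend on $n$. We can take $U$ from a countable base, and take $T$ and the bound to be integers. When these data and $\Sigma$ are fixed, the set of $n$ at which a continuous function obeys the bound is closed. For this reason the sets $E$ in Section 4 need not be measurable.
\end{remark}

\section{Some auxiliary results}
The first lemma allows us to enlarge the aperture $U$ wherever $\omega_E$ is small.

\begin{lemma}\label{shadow}
Let $U\subset N$ be open and nonempty, and let $R>0$. There is $\delta>0$ with the following property. If $E\subset N$ is Borel, $\omega_E(x)<\delta$ and $d(x,y)\le R$, then $y=ne^{Y(y)}v$ for some $n\in E$ and $v\in U$.
\end{lemma}
\begin{proof}
By Harnack's inequality, $\delta=\inf\{\nu(s\cdot U^{-1}):d(o,s)\le R\}$ is positive. Write $y=xs$. If $y\cdot U^{-1}$ did not meet $E$, we would have
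\[
\omega_E(x)=\nu\big(x^{-1}\cdot(N\setminus E)\big)\ge\nu(s\cdot U^{-1})\ge\delta .
\]
So $n=y\cdot v^{-1}\in E$ for some $v\in U$, and this means that $y=ne^{Y(y)}v$.
\end{proof}

\begin{lemma}\label{drift}
\begin{enumerate}
\item[i)] For $H\in\fa^+$ there are steps $\sigma_{t,H}$, with bounded densities, such that $b(\sigma_{t,H})/t\to H$ as $t\to\infty$.
\item[ii)] There is a step $\kappa$, whose drift is a positive multiple of $H_\rho$, such that $\mathcal M_\kappa u=u$ for all harmonic $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
i) Let $\sigma_{t,H}$ be the $K$-average of the normalized volume on $B(e^{tH},1)$. Its drift is within distance $1$ of $\int_KY(ke^{tH}o)\,dk$. Almost every $k\in K$ can be written as $ne^{Z}n^+m$ with $n\in N$, $Z\in\fa$, $n^+\in N^+$, $m\in M$. For such $k$,
\[
ke^{tH}o=ne^{Z+tH}(e^{-tH}n^+e^{tH})o,
\]
and the factor in parentheses tends to the identity. Thus $Y(ke^{tH}o)/t\to H$. This quotient is bounded by $|H|$, so dominated convergence applies.

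ii) Let $\kappa$ be the average over $1\le R\le2$ of the harmonic measures of $B(o,R)$ at $o$. This is a step which reproduces harmonic functions. Differentiating $\Delta e_\lambda=(|\lambda|^2-|\rho|^2)e_\lambda$ at $\lambda=\rho$ gives $\Delta Y=2H_\rho$. The assertion about the drift now follows from Green's formula on the balls.
\end{proof}

Next comes the conservation law. Elements of the enveloping algebra $\mathcal U(\fs)$ are regarded as left invariant operators on $S$.

\begin{lemma}\label{conservation}
Let $H\in\fa^+$. There are a polynomial $p$ with $p(0)=1$ and operators $E_i\in\mathcal U(\fs)$ such that every strongly harmonic $u$ satisfies
\[
H\,p(H)u=\sum_iV_iE_iu .
\]
\end{lemma}
\begin{proof}
We have $\mathcal U(\fs)=\mathcal U(\fa)\oplus\fn\,\mathcal U(\fs)$, and the second summand consists exactly of the operators which annihilate every $e_\lambda$. Write
\[
\prod_{w\in W}\big(z-(w\lambda)(H)\big)=\sum_jc_j(\lambda)z^j .
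\]
The polynomials $c_j$ are $W$-invariant, so $c_j=c_{D_j}$ for $G$-invariant operators $D_j$. Put $D=\sum_j(H+\rho(H))^jD_j$. Then $De_\lambda=\sum_j\lambda(H)^jc_j(\lambda)e_\lambda=0$, and hence $D\in\fn\,\mathcal U(\fs)$. For strongly harmonic $u$ we have $D_ju=c_j(\rho)u$, so that
\[
Du=H\prod_{w\ne1}\big(H+(\rho-w\rho)(H)\big)u .
\]
The numbers $(\rho-w\rho)(H)$, $w\neq1$, are positive. Dividing by their product proves the lemma.
\end{proof}

In the rest of this section we fix a compact convex set $\Theta\subset\fa^+$, and put $\theta_0=\max_{Z\in\Theta}|Z|$.

\begin{lemma}\label{steer}
There are $\tau\ge1$ and finitely many steps $\kappa_i$ with the following properties.
\begin{enumerate}
\item[i)] The density of each $\kappa_i$ is bounded. On $B(o,R_0)$, where $R_0=\tau\theta_0+1$, it is bounded below by a positive constant.
\item[ii)] For all $Z\in\tau\Theta$ and $\xi\in\fa$ there is $i$ with $\langle b(\kappa_i)-Z,\xi\rangle\le-|\xi|$.
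\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\eta>0$ and finitely many $H_i\in\fa^+$ whose convex hull contains the closed $3\eta$-neighbourhood of $\Theta$. Choose $\varepsilon\in(0,1)$ with $\varepsilon(|H_i|+\theta_0+1)\le\eta$ for all $i$. By Lemma \ref{drift} there is $\tau\ge\max(1,1/\eta)$ with $|b(\sigma_{\tau,H_i})-\tau H_i|\le\eta\tau$ for all $i$. Let $\sigma$ be the normalized volume on $B(o,R_0)$, and put
\[
\kappa_i=(1-\varepsilon)\sigma_{\tau,H_i}+\varepsilon\sigma .
\]
Then i) holds, and $|b(\kappa_i)-\tau H_i|\le2\eta\tau$. Since $\min_i\langle\tau H_i-Z,\xi\rangle\le-3\eta\tau|\xi|$, we get ii).
\end{proof}

Fix $R_1\geq1$ such that all $\kappa_i$ are supported in $B(o,R_1-\tau\theta_0)$, and put
\begin{equation}\label{Lambda}
\beta=\frac1{4R_1^2},\qquad\Lambda=\frac3\beta .
\end{equation}
These constants depend only on $X$ and $\Theta$.

Let $\gamma$ be a $\Theta$-path and $Z_k=\gamma(k\tau)$. Let $i(k,\xi)$ be the least index satisfying Lemma \ref{steer} ii) for $Z=Z_{k+1}-Z_k$. The \emph{steered walk} is the Markov chain $g_{k+1}=g_ks_{k+1}$ on $S$ in which, given the past $\mathcal F_k$,
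\[
s_{k+1}\ \text{ has law }\ \kappa_{i(k,\xi_k)},\qquad\text{where }\ \xi_k=Y(g_k)-Z_k .
\]
Its law, when it starts from $g$ at time $j$, is denoted by $\PP_{j,g}$. Each $g_k$ lies in a deterministic compact set. Therefore $u(g_k)$ is a martingale for every strongly harmonic $u$, whatever the growth of $u$.

\begin{lemma}\label{walk}
The following hold under $\PP_{j,g}$.
\begin{enumerate}
\item[i)] $\EE\,e^{\beta|\xi_k|}\le e^{\beta|\xi_j|}+C$ for $k\ge j$, with $C$ independent of $j,k,g$. Almost surely, $|\xi_k|\le(2/\beta)\log k$ for all large $k$.
\item[ii)] Almost surely there is $n_\infty\in N$ such that $g_k\cdot m\to n_\infty$ for all $m\in N$. The conditional law of $n_\infty$ given $\mathcal F_k$ is $P(g_k,n)\,dn$.
\end{enumerate}
\end{lemma}
\begin{proof}
i) The increments of $\xi_k$ are bounded by $R_1$. We use the inequality
\[
|\xi+\xi'|-|\xi|\le\frac{\langle\xi',\xi\rangle}{|\xi|}+\frac{|\xi'|^2}{2|\xi|}
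\]
and Lemma \ref{steer} ii). They show that the conditional mean of $|\xi_{k+1}|-|\xi_k|$ is at most $-1/2$ when $|\xi_k|\ge R_1^2$. Since $e^x\le1+x+x^2$ for $|x|\le1$, it follows that in all cases
\[
\EE\big[e^{\beta|\xi_{k+1}|}\mid\mathcal F_k\big]\le(1-\beta/4)\,e^{\beta|\xi_k|}+C .
\]
Iteration gives the first claim. (This is the usual drift argument; see \cite{Ha}.) The second claim follows from the Borel--Cantelli lemma.

ii) Write $g_k=n_ke^{Y_k}$. Then $n_{k+1}=n_km_{k+1}^{Y_k}$, with $m_{k+1}$ in a fixed compact subset of $N$. By i), almost surely $\alpha(Y_k)\ge ck$ for all $\alpha>0$ and all large $k$. So $\{n_k\}$ is a Cauchy sequence for a left invariant Riemannian metric on $N$, and its limit $n_\infty$ has the stated property. If $f$ is bounded and continuous on $N$, then $Pf(g_k)$ is a bounded martingale converging to $f(n_\infty)$. Hence $\EE[f(n_\infty)\mid\mathcal F_k]=Pf(g_k)$.
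\end{proof}

For $n\in N$, let $\PP^n_{j,g}$ be the law whose restriction to $\mathcal F_k$ has density $P(g_k,n)/P(g,n)$ with respect to $\PP_{j,g}$. By Lemma \ref{walk} ii), the joint law of the path and of $n_\infty$ under $\PP_{j,g}$ is
\begin{equation}\label{disint}
\int_N\big(\PP^n_{j,g}\otimes\delta_n\big)\,P(g,n)\,dn .
\end{equation}
The next lemma says that the conditioned walk detects every sequence which approaches $n$ along $\gamma$.

\begin{lemma}\label{visit}
Let $n\in N$ and $\varepsilon>0$. Let $k_l\to\infty$ be integers, and let $\{y_l\}$ be a bounded sequence in $X$. Then, $\PP^n_{0,o}$-almost surely,
\[
d(g_{k_l},ne^{Z_{k_l}}y_l)<\varepsilon\quad\text{for infinitely many $l$.}
\]
\end{lemma}
\begin{proof}
We may assume that $\varepsilon\le1/4$. Put $x_k=e^{-Z_k}n^{-1}g_k$, so that $Y(x_k)=\xi_k$. By (\ref{kernel}), under the conditioned law $\{x_k\}$ is a Markov chain which moves from $x$ at time $k$ to $e^{Z_k-Z_{k+1}}xs$, where $s$ has law
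\[
\frac{h(xs)}{h(x)}\,d\kappa_{i(k,Y(x))}(s).
\]
This rule does not involve $n$. We write $\QQ_{j,x}$ for the law of this chain started from $x$ at time $j$. By Harnack's inequality, the factor $h(xs)/h(x)$ lies between two positive constants.

We first claim that for every compact $C_0\subset X$, the laws of $x_k$ under $\QQ_{j,x}$, for $k\ge j$ and $x\in C_0$, form a tight family. To see this, start the unconditioned walk at time $j$ from $e^{Z_j+\xi}$. By Lemma \ref{walk} ii), $\zeta_k=g_k^{-1}\cdot n_\infty$ has law $\nu$. Moreover,
\[
e^{-Z_k}n_\infty^{-1}g_k=e^{\xi_k}\zeta_k^{-1}.
\]
Thus (\ref{disint}) gives, for every compact $C_1\subset X$,
\[
\int_N\QQ_{j,e^\xi\zeta^{-1}}(x_k\notin C_1)\,d\nu(\zeta)=\PP_{j,e^{Z_j+\xi}}\big(e^{\xi_k}\zeta_k^{-1}\notin C_1\big).
\]
By Lemma \ref{walk} i), the right side is small when $C_1$ is large, uniformly for $k\ge j$ and for $\xi$ in a given ball. Now for $x\in C_0$, the law of $x_{j+1}$ under $\QQ_{j,x}$ has uniformly bounded density and support in a fixed compact set. It is therefore dominated by a fixed multiple of the image of $\mathbf 1_{\{|\xi|\le C\}}\,d\xi\,d\nu(\zeta)$ under the diffeomorphism $(\xi,\zeta)\mapsto e^\xi\zeta^{-1}$. The Markov property at time $j+1$ proves the claim.

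We next claim that for every compact $C_1\subset X$ there are an integer $q$ and $c>0$ such that
\begin{equation}\label{minor}
\QQ_{k-q,x}\big(d(x_k,y_l)<\varepsilon\big)\ge c\qquad\text{for all $k\ge q$, $x\in C_1$ and all $l$.}
\end{equation}
If $s_1,\dots,s_q$ are the increments, this event is $d(s_1\cdots s_q,z)<\varepsilon$, where $z=x^{-1}e^{Z_k-Z_{k-q}}y_l$. For $q$ large,
\[
d(o,z)\le q\tau\theta_0+C\le q(R_0-1/2).
\]
Take equally spaced points $o=z_0,\dots,z_q=z$ on the geodesic from $o$ to $z$. Every point of $B(z_a,\varepsilon)$ is within distance $R_0$ of every point of $B(z_{a-1},\varepsilon)$. By Lemma \ref{steer} i), the probability that $s_1\cdots s_a\in B(z_a,\varepsilon)$ for all $a\le q$ is bounded below. This proves (\ref{minor}).

Let $\mathcal A$ be the event that $d(x_{k_l},y_l)<\varepsilon$ for infinitely many $l$. Given $C_0$, use the first claim to choose $C_1$ with $\QQ_{j,x}(x_k\in C_1)\ge1/2$ for $k\ge j$ and $x\in C_0$. By (\ref{minor}),
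\[
\QQ_{j,x}(\mathcal A)\ge\limsup_{l\to\infty}\QQ_{j,x}\big(d(x_{k_l},y_l)<\varepsilon\big)\ge c/2,\qquad j\geq0,\ x\in C_0 .
\]
By L\'evy's zero-one law, $\QQ_{j,x_j}(\mathcal A)\to\mathbf 1_{\mathcal A}$ almost surely. So $\mathcal A$ occurs almost surely on the event that $x_j\in C_0$ infinitely often. By tightness, the probability of the latter event tends to $1$ as $C_0$ exhausts $X$.
\end{proof}

\section{Main theorems}
We begin with Calder\'on's theorem, which we prove for subcones of the chamber as well.

\begin{theorem}\label{calderon}
Let $\mathfrak c=\{Y:\ell_j(Y)>0\text{ for all }j\}$ be a nonempty cone in $\fa^+$, defined by finitely many linear forms $\ell_j$ of norm one. Suppose that $u$ is strongly harmonic, or that $u$ is harmonic and $H_\rho\in\mathfrak c$. Suppose that at each point $n$ of a set $E\subset N$, the function $u$ is bounded on some region $\Gamma(n,\{\min_j\ell_j>T\},U)$. Then for almost every $n\in E$, the functions $x\mapsto u(ne^Yx)$ converge locally uniformly to a constant as $\min_j\ell_j(Y)\to\infty$.

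In particular, a harmonic function which is bounded on an admissible domain at each point of $E$ has an admissible limit at almost every point of $E$.
\end{theorem}
\begin{proof}
By Remark \ref{closed} we may assume that $E$ is closed, that $T$ and $U$ are fixed, and that $|u|\le1$ on all the regions. Lemma \ref{drift} gives a step $\kappa$ with $b(\kappa)\in\mathfrak c$ and $\mathcal M_\kappa u=u$. Let $\kappa$ be supported in $B(o,R)$, and take $\delta$ from Lemma \ref{shadow}. Since $\ell_j(b(\kappa))>0$, there is $\varepsilon>0$ with $\int e^{-\varepsilon\ell_j(Y(s))}d\kappa(s)\le1$ for all $j$. Hence the function
\[
q(x)=\delta^{-1}\omega_E(x)+\sum_je^{-\varepsilon(\ell_j(Y(x))-T-R)}
\]
satisfies $\mathcal M_\kappa q\le q$. Let $\Omega=\{q<1\}$, and let $\Omega'$ be its $R$-neighbourhood. By Lemma \ref{shadow}, $|u|\le1$ on $\Omega'$.

Put $u_k=\mathcal M_\kappa^k(u\mathbf 1_\Omega)$, so that $|u_k|\le1$. We claim that $|u-u_k|\le2q$ on $\Omega'$. On $\Omega'\setminus\Omega$ this is clear, because $q\ge1$ there. On $\Omega$ it is trivial for $k=0$, and it follows by induction from $u-u_{k+1}=\mathcal M_\kappa(u-u_k)$.

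Let $\tilde u$ be a weak* limit point in $L^\infty(X)$ of the Ces\`aro means of $\{u_k\}$. Then $\mathcal M_\kappa\tilde u=\tilde u$ almost everywhere, so $\tilde u$ has the continuous representative $\mathcal M_\kappa\tilde u$. By Lemma \ref{known} i), $\tilde u=Pf$ with $f\in L^\infty(N)$. We conclude that
\[
|u-Pf|\le2q\quad\text{on }\Omega .
\]
If $\min_j\ell_j(Y)\to\infty$, then $\min_{\alpha>0}\alpha(Y)\to\infty$. So by Lemma \ref{known} ii), for almost every $n\in E$ we have $q(ne^Yx)\to0$ and $Pf(ne^Yx)\to f(n)$, locally uniformly in $x$. This proves the first assertion. The second is the case $\mathfrak c=\fa^+$.
\end{proof}

Our main result replaces the cone by a tube.

\begin{theorem}\label{main}
Let $u$ be strongly harmonic on $X$, and let $E\subset N$.
\begin{enumerate}
\item[(i)] Let $H\in\fa^+$. Suppose that at each $n\in E$, the function $u$ is bounded on a tube around the ray $tH$ whose width, which may depend on $n$, tends to infinity. Then $u$ has a restricted limit along this ray at almost every $n\in E$.
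\item[(ii)] Let $\gamma$ be a $\Theta$-path, and let $\Lambda=\Lambda(X,\Theta)$ be as in \textup{(\ref{Lambda})}. Suppose that $u$ is real, and that at each $n\in E$ it is bounded below on a tube of width $\Lambda\log t$ around $\gamma$. Then $u$ has a restricted limit along $\gamma$ at almost every $n\in E$.
\end{enumerate}
\end{theorem}
\begin{proof}
We start with (i). Let $L,R,T$ be integers, and let $U$ belong to a countable base. Consider the closed set $F$ of those $n$ for which $|u(ne^{tH+Y}v)|\le L$ whenever $t\ge T$, $|Y|\le R$ and $v\in U$. For almost every $n\in F$ we have $\omega_F(ne^{tH})\to0$. Lemma \ref{shadow} then gives $|u|\le L$ on $B(ne^{tH},R)$ for all large $t$. There are countably many such sets, and the widths tend to infinity. So for almost every $n\in E$ there is $L$ such that
\begin{equation}\label{allballs}
\limsup_{t\to\infty}\ \sup_{B(ne^{tH},R)}|u|\le L\qquad\text{for every }R>0.
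\end{equation}
It is therefore enough to prove the following: if $F\subset N$ is compact and $u$ is bounded on the union of the balls $B(ne^{tH},2)$, $n\in F$, $t\ge T$, then $u$ has a restricted limit at almost every $n\in F$ satisfying (\ref{allballs}).

We construct a cut-off function on the group $S_H=N\exp(\R H)$. Put $r_F(n)=\min_{n'\in F}\|n'^{-1}n\|$ and
\[
\Omega_c=F\exp(\R H)\,O_c=\{ne^{tH}:r_F(n)<ce^{-t}\}.
\]
Fix $c$ with $O_{2c}\subset B(o,1)$. Choose a neighbourhood $\mathcal O$ of $o$ in $S_H$ such that $O_{c/2}\mathcal O\subset\exp(\R H)O_c$ and $O_c\mathcal O^{-1}\subset\exp(\R H)O_{2c}$. Take $0\le\eta\in C_c^\infty(\mathcal O)$ with integral one for the left Haar measure, and set
\[
\chi(x)=\int_{S_H}\mathbf 1_{\Omega_c}(y)\,\eta(x^{-1}y)\,dy .
\]
Then $\chi$ is smooth, $0\le\chi\le1$, and its left invariant derivatives are bounded. It equals $1$ on $\Omega_{c/2}$ and $0$ outside $\Omega_{2c}$.

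In the notation of Lemma \ref{conservation}, let $I=p(H)u$ and $J_i=E_iu$. By (\ref{interior}), these functions are bounded on $\Omega_{2c}\cap\{t\ge T\}$. For a function $\psi$ on $S_H$ write $\psi_t(n)=\psi(ne^{tH})$. Then $(H\psi)_t=\partial_t\psi_t$ and $(V_i\psi)_t=e^{-a_it}V_i(\psi_t)$. Lemma \ref{conservation} becomes
\begin{equation}\label{balance}
\partial_t(\chi I)_t=\sum_ie^{-a_it}V_i\big((\chi J_i)_t\big)+\mathcal E_t,\qquad \mathcal E=(H\chi)I-\sum_i(V_i\chi)J_i .
\end{equation}
For $t\ge T$ the term $\mathcal E_t(n)$ is bounded, and it vanishes unless $c/2\le e^tr_F(n)\le2c$. Hence
\[
\int_T^\infty|\mathcal E_t(n)|\,dt\le C\,\mathbf 1_{N\setminus F}(n).
\]
Let $f\in L^\infty(N)$ be a weak* limit of $(\chi I)_{t'}$ along some sequence $t'\to\infty$. Integrating (\ref{balance}) against $\varphi\in C_c^\infty(N)$, we obtain for $t\ge T$
\begin{equation}\label{weak}
\Big|\int_N\big((\chi I)_t-f\big)\varphi\Big|\le C\sum_ie^{-a_it}\|V_i\varphi\|_1+C\int_{N\setminus F}|\varphi| .
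\end{equation}

Let $n\in F$ be a Lebesgue point of $f$ and of $\mathbf 1_F$ which satisfies (\ref{allballs}). Consider the dilates $u^s(x)=u(ne^{sH}x)$. By (\ref{allballs}) and (\ref{interior}), every sequence $s\to\infty$ has a subsequence along which $u^s$ converges, locally uniformly with all derivatives, to a bounded harmonic function on the whole of $X$. By Lemma \ref{known} i), this limit is $P\phi$ for some $\phi\in L^\infty(N)$.

Fix $\varphi\in C_c^\infty(N)$ and $t>0$. Define $\varphi^s$ by $\varphi^s(nm^{sH})=e^{2s\rho(H)}\varphi(m)$, so that $\|V_i\varphi^s\|_1=e^{a_is}\|V_i\varphi\|_1$. We apply (\ref{weak}) to $\varphi^s$ at time $s+t$, and let $s\to\infty$ along the subsequence. Since $\chi_{s+t}=1$ on $F$ and $\int_{N\setminus F}|\varphi^s|\to0$, we get
\[
\Big|\int_N\big((p(H)P\phi)(me^{tH})-f(n)\big)\varphi(m)\,dm\Big|\le C\sum_ie^{-a_it}\|V_i\varphi\|_1 .
\]
Now let $t\to\infty$. By Lemma \ref{known} ii), (\ref{interior}) and $p(0)=1$, the functions $(p(H)P\phi)(me^{tH})$ converge boundedly to $\phi(m)$ for almost every $m$. Therefore $\phi=f(n)$ almost everywhere. Thus the constant $f(n)$ is the only limit point of $u^s$, which proves (i).

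We turn to (ii). By Remark \ref{closed}, and after adding a constant to $u$, we may assume that $E$ is closed and that $u\ge1$ on all the tubes, with $T$ and $U$ fixed. We run the steered walk under $\PP_{0,o}$. Take $\delta$ from Lemma \ref{shadow} with $R=R_1$, and consider the events
\[
\mathcal B_k=\{\omega_E(g_k)<\delta,\ \ |\xi_k|\le(2/\beta)\log k\}\in\mathcal F_k .
\]
For large $k$ we have $k\tau\geq T$ and $(2/\beta)\log k+R_1\le\Lambda\log(k\tau)$. For such $k$, Lemma \ref{shadow} shows that $u\ge1$ on $B(g_k,R_1)$ whenever $\mathcal B_k$ occurs. In that case both $u(g_k)$ and $u(g_{k+1})$ are at least $1$.

For large $j$, let $T_j$ be the first time $k\ge j$ at which $\mathcal B_k$ fails. Then $\mathbf 1_{\mathcal B_j}u(g_{k\wedge T_j})$, $k\ge j$, is a nonnegative martingale, so it converges almost surely. By Lemma \ref{walk} ii),
\[
\omega_E(g_k)=\PP_{0,o}(n_\infty\notin E\mid\mathcal F_k)\to0\quad\text{almost surely on }\{n_\infty\in E\}.
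\]
Together with Lemma \ref{walk} i), this shows that almost surely on $\{n_\infty\in E\}$ we have $T_j=\infty$ for all large $j$. Hence $u(g_k)$ converges on this event to a limit in $[1,\infty)$. By (\ref{disint}), for almost every $n\in E$,
\begin{equation}\label{pathlimit}
u(g_k)\ \text{ converges to a limit }\ u_\infty\in[1,\infty),\qquad\PP^n_{0,o}\text{-almost surely.}
\end{equation}

Fix such an $n$, for which also $\omega_E(ne^{Z_k})\to0$. By Lemma \ref{shadow}, for each $R$ we have $u\ge1$ on $B(ne^{Z_k},R+1)$ when $k$ is large. By (\ref{interior}), $\log u$ is then $C$-Lipschitz on $B(ne^{Z_k},R)$, with $C$ depending only on $X$.

Suppose that $u(ne^{\gamma(t_l)}x_l)\to L\in[1,\infty]$, where $t_l\to\infty$ and $\{x_l\}$ is bounded. With $k_l=\lfloor t_l/\tau\rfloor$, we can write $e^{\gamma(t_l)}x_l=e^{Z_{k_l}}y_l$ for a bounded sequence $\{y_l\}$. Lemma \ref{visit} and (\ref{pathlimit}) give $|\log L-\log u_\infty|\le C\varepsilon$ almost surely, for each $\varepsilon>0$. So $L$ is finite and $u_\infty=L$ almost surely. In particular, $L$ does not depend on the sequences $\{t_l\}$ and $\{x_l\}$. This proves (ii).
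\end{proof}

Carleson's theorem in arbitrary rank now follows.

\begin{corollary}\label{carleson}
Let $u$ be a real strongly harmonic function which is bounded below on an admissible domain at each point of $E\subset N$. Then there is $f:E\to\R$ such that, for every $H\in\fa^+$, the function $u$ has restricted limit $f(n)$ along the ray $tH$ at almost every $n\in E$.
\end{corollary}
\begin{proof}
An admissible domain contains a tube of width $\Lambda\log t$ around any $\Theta$-path. So Theorem \ref{main} (ii) applies to all such paths, and it remains to compare two rays $tH$ and $tH'$. For small $\varepsilon>0$, the vectors $H'-\varepsilon H$ and $H-\varepsilon H'$ lie in $\fa^+$. Let $\Theta$ be the segment joining them. The polygonal line through $H,\varepsilon^{-1}H',\varepsilon^{-2}H,\dots$ can be parametrized as a $\Theta$-path, and it meets both rays arbitrarily far out. Hence the limits along the two rays agree almost everywhere on $E$.
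\end{proof}

Finally, we show that strong harmonicity and the conditions on the width cannot be dropped.

\begin{theorem}\label{sharp}
Let $X$ have rank $r\geq2$, and let $H\in\fa^+$.
\begin{enumerate}
\item[(a)] Let $U$ be a bounded open neighbourhood of $o$ in $N$. There are a harmonic function $u$ on $X$ and a set $E\subset N$ of positive measure such that, for every $n\in E$, we have $u\ge-1$ on $\Gamma(n,\fa,U)$ and $\limsup_{t\to\infty}u(ne^{tH})=\infty$.
\item[(b)] There is a complex valued strongly harmonic function $u$ which is bounded on every tube of bounded width around the ray $tH$, such that $\lim_{t\to\infty}u(ne^{tH})$ exists for no $n\in N$.
\item[(c)] On the product of two hyperbolic planes, for a suitable $H$, there is a strongly harmonic $u$ which is bounded below on all tubes of width $\frac1{16}\log t$ around the ray $tH$, such that $\limsup_{t\to\infty}u(ne^{tH})=\infty$ for almost every $n$.
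\end{enumerate}
\end{theorem}
\begin{proof}
(a) We recall Runge's method of moving poles. Let $y_0,y_1,\dots$ be points at consecutive distances $1/4$ on a geodesic ray. Suppose that a measure on $\partial B(y_l,1)$ annihilates $\mathcal G(\cdot,y)$ for all $y\in B(y_{l+1},1/4)$. By analyticity it does so for all $y\in B(y_l,1)$. By the Hahn--Banach theorem and the maximum principle, a finite linear combination of Green functions with poles in $B(y_l,1/4)$ can therefore be approximated, uniformly outside $B(y_l,1)$, by one with poles in $B(y_{l+1},1/4)$. We iterate this with summable errors. It follows that, outside the $1$-neighbourhood of the ray, $\mathcal G(\cdot,y_0)$ is a uniform limit of functions harmonic on all of $X$.

Fix a compact set $E_0\subset N$ of positive measure and an integer $j\ge1$. We choose a large number $k$, and then $t$ large in terms of $j$ and $k$. Let $\{n_i\}$ be a maximal subset of $E_0$ for which the sets $n_i(O_k)^{tH}$ are disjoint. It has at most $Ce^{2t\rho(H)}/|O_k|$ elements. Let $\mathcal T_j$ be the union of the $1$-neighbourhoods of the rays $\{n_ie^{t'H}:t'\ge t\}$.

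Take $c_0$ such that $s\cdot U^{-1}\subset O_{c_0}$ for all $s\in B(o,1)$. If $x=ne^Yv\in\mathcal T_j$ with $v\in U$, then $n=x\cdot v^{-1}$ belongs to $F_j=\bigcup_in_i(O_{c_0})^{tH}$. Since $|F_j|\le C/|O_k|$, we can fix $k$, independently of $t$, so that $|F_j|\le2^{-j-1}|E_0|$.

Put $\pi=\sum_i\mathcal G(\cdot,n_ie^{tH})$. By maximality, for $n\in E_0$ the point $ne^{tH}$ lies within a distance depending only on $k$ of one of the poles. So $\pi(ne^{tH})\ge c_k>0$. On the other hand, Harnack's inequality and Lemma \ref{known} iii) give
\[
\pi\le C_j\,t^{-(r-1)/2}\quad\text{on }B(o,j).
\]
As $r\ge2$, we can take $t=t_j\geq j$ so large that $\mathcal T_j$ misses $B(o,j)$, and $j\pi/c_k\le2^{-j}$ on that ball. By moving the poles we find a real harmonic function $u_j$ on $X$ with $|u_j-j\pi/c_k|\le2^{-j}$ outside $\mathcal T_j$.

The series $u=\sum_ju_j$ converges locally uniformly, and $E=E_0\setminus\bigcup_jF_j$ has positive measure. For $n\in E$, the region $\Gamma(n,\fa,U)$ misses every $\mathcal T_j$. Hence $u\ge-1$ on it, and $u(ne^{t_jH})\ge j-1$.

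(b) We use a Whittaker integral of the type introduced in \cite{Ja}. Let $\alpha\ne\alpha'$ be simple roots, with reflections $s_\alpha$, $s_{\alpha'}$, and put $\mu=s_{\alpha'}\rho$. Then $\langle\mu,\alpha\rangle>0$ and $(\mu-\rho)(H)<0$. Let $k_\alpha\in K$ represent $s_\alpha$. Write $N=N'N_\alpha$, where $N_\alpha=\exp(\fg_{-\alpha}+\fg_{-2\alpha})$ and $N'$ corresponds to the remaining root spaces. The group $N'$ is normalized by $N_\alpha$ and by $k_\alpha$. Let $\ell\neq0$ be a linear form on $\fn$ which vanishes on all root spaces except $\fg_{-\alpha}$. Then $\psi(m)=e^{i\ell(\log m)}$ is a character of $N$.

The function $F(x)=e_{s_\alpha\mu}(k_\alpha x)$ is positive and strongly harmonic. Its integral over $N_\alpha$ is the rank one integral of Gindikin and Karpelevich, which converges because $\langle\mu,\alpha\rangle>0$ (see \cite[Ch.~IV, \S6]{He}). Define
\[
u_0(x)=\int_{N_\alpha}F(mx)\,\overline{\psi(m)}\,dm .
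\]
The Jacobian of $m\mapsto m^Y$ on $N_\alpha$ is $e^{(s_\alpha\rho-\rho)(Y)}$. So a change of variables gives
\[
u_0(ne^Y)=\psi(n)\,e^{(\mu-\rho)(Y)}\,\Phi(e^{-\alpha(Y)}),\qquad\Phi(z)=\int_{N_\alpha}F(m)\,e^{-iz\ell(\log m)}\,dm .
\]
The same computation without $\psi$ shows that the integral converges absolutely and is locally bounded. Thus $u_0$ inherits the mean value property, and is strongly harmonic. The function $\Phi$ is continuous and $\Phi(0)>0$. It is rapidly decreasing, as we see by integrating by parts and using (\ref{interior}). Hence there is $c>0$ such that
\[
|u_0(ne^{tH+Y})|\le C_R\,e^{-c|t|},\qquad n\in N,\ t\in\R,\ |Y|\le R .
\]
Also, $u_0(e^{t_0H})\ne0$ for some $t_0$.

It follows that $u(x)=\sum_{j\ge1}u_0(e^{-j^2H}x)$ is strongly harmonic and is bounded on every tube of bounded width. For every $n\in N$, the quantity $|u(ne^{tH})|$ tends to $|u_0(e^{t_0H})|$ along $t=j^2+t_0$, and to $0$ along $t=j^2+j$.

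(c) We use coordinates $z_a=x_a+iy_a$, $y_a=e^{-Y_a}$ $(a=1,2)$, and take $H=(2,1)$. Let
\[
g(z)=\operatorname{Re}\frac{e^{2\pi iz}}{1-e^{2\pi iz}},\qquad u(z_1,z_2)=\sum_{j\ge1}j^{-1/4}\,b_j^{1/2}\,y_2\,g(b_jz_1),\qquad b_j=2^{j^2}.
\]
The series converges locally uniformly. Its sum is harmonic in each variable, and so is strongly harmonic. Since $g(x+iy)\ge-e^{-2\pi y}$, the negative parts of the terms add up, for $y_1\le1/2$, to at most
\[
\frac{y_2}{\sqrt{y_1}}\sum_jj^{-1/4}(b_jy_1)^{1/2}e^{-2\pi b_jy_1}\le C\frac{y_2}{\sqrt{y_1}}\Big(\log\frac1{y_1}\Big)^{-1/8}.
\]
Here we have split the sum according as $b_j\ge y_1^{-1/2}$ or not. When $|Y-tH|\le\frac1{16}\log t$, we have $y_2/\sqrt{y_1}\le t^{1/8}$ and $\log(1/y_1)\ge t$. So the sum of the negative parts is bounded on the tubes.

Consider the event that the binary digits of $x_1$ in the places $j^2+1,\dots,j^2+\lceil\log_2j\rceil$ all vanish. These events are independent, and have probabilities at least $1/(2j)$. So for almost every $x_1$ there are infinitely many $j$ with $\operatorname{dist}(b_jx_1,\mathbb Z)\le1/j$. For large such $j$, take the point of the ray with $y_1=y_2^2=1/(jb_j)$. There $g(b_jz_1)\ge cj$, and hence $u\ge cj^{1/4}-C$.
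\end{proof}

\begin{remark}
In Corollary \ref{carleson}, restricted limits cannot be replaced by admissible limits. On the bidisc, admissible limits may fail to exist almost everywhere even for the Poisson integral of a positive integrable function (see \cite[Ch.~XVII]{Zy}). We have not determined the best constant $\Lambda$ in Theorem \ref{main} (ii), and we do not claim that logarithmic width is necessary for every pair $(X,H)$.
\end{remark}

\end{document}
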